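\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tor}{tor}
\DeclareMathOperator{\im}{im}
\newcommand{\HBM}{\mathrm{H}^{\mathrm{BM}}}
\newcommand{\Cp}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
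\newcommand{\OO}{\mathcal{O}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ug}{{\underline{\gamma}}}
\newcommand{\ue}{{\underline{\epsilon}}}

\begin{document}

\title[Purity and Kac's conjecture for torsion classes]{Purity of nilpotent endomorphism stacks and Kac's conjecture for torsion classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A real weight on the vertices of a finite quiver determines a torsion-free class of representations. We prove that the absolutely indecomposable objects of every such class are counted by a polynomial with nonnegative coefficients, which is zero or monic of the expected degree, and which grows coefficientwise with the class. The zero weight gives Kac's positivity conjecture. It follows that every Kac polynomial splits into positive pieces indexed by the maximal Harder--Narasimhan slope. The proof combines a purity theorem for stacks of nilpotent endomorphisms with an elementary freeness theorem for their Chow groups.
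\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Fix a finite quiver $Q$, with Ringel form $\chi$. Kac \cite{Kac} showed that the absolutely indecomposable representations of $Q$ over $\FF_q$ of dimension vector $\gamma$ are counted by a polynomial $a_\gamma(q)$, which is zero or monic of degree $1-\chi(\gamma,\gamma)$. He conjectured that its coefficients are nonnegative. This was proved for indivisible $\gamma$ by Crawley-Boevey and Van den Bergh \cite{CBVdB} and in general by Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}. Further proofs are due to Davison \cite{Dav} and to Dobrovolska, Ginzburg and Travkin \cite{DGT}. In this paper we show that positivity persists when the category of representations is cut at an arbitrary Harder--Narasimhan slope.

Let $\theta\in\mathbb{R}^{Q_0}$ be any weight. Call a representation \emph{torsion-free} if $\theta\cdot\dim N\leq 0$ for each of its subrepresentations $N$, and let $a^\theta_\gamma(q)$ be the number of isomorphism classes of absolutely indecomposable torsion-free representations of dimension $\gamma$ over $\FF_q$. Our main result, Theorem \ref{main}, produces a finite-dimensional graded quotient $B^\theta_\gamma$ of the ring of tautological classes with
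\begin{equation}\label{introeq}
a^\theta_\gamma(q)=\sum_{j\geq 0}\dim (B^\theta_\gamma)_j\; q^{\,1-\chi(\gamma,\gamma)-j}\in\mathbb{N}[q].
\end{equation}
So $a^\theta_\gamma$ has nonnegative coefficients, and is zero or monic of degree $1-\chi(\gamma,\gamma)$. An inclusion of torsion-free classes induces a surjection of these rings, and hence a coefficientwise inequality of polynomials. It follows that Kac's conjecture holds one slope at a time: for any slope stability, the absolutely indecomposable representations with a given maximal slope are counted by a polynomial in $\mathbb{N}[q]$ (Corollary \ref{slopes}). This fails if the whole Harder--Narasimhan type is prescribed (Example \ref{sharp}).

Some special cases have a history. For $\theta=0$ we recover $a_\gamma$. On the hyperplane $\theta\cdot\gamma=0$, torsion-free means semistable. There Hua \cite{Hua21} gave a formula for the count, and positivity is the generalised Kac conjecture of Mozgovoy and Reineke \cite[Conj.~7.16]{MR}. If moreover $Q$ is acyclic and semistability implies stability, then $a^\theta_\gamma$ is the Poincar\'e polynomial of a projective moduli space, computed by Reineke \cite{Rei}. Our main concern is the open half-space $\theta\cdot\gamma<0$, where one counts representations of many Harder--Narasimhan types at once, in a category that is usually not abelian. The closest earlier results we know there are the polynomiality theorems of Schiffmann \cite{Sch} for bundles with positive slopes on a curve, and of Plamondon and Schiffmann \cite{PS} for canonical algebras.

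Like \cite{Dav}, we work with the stack $\fZ_\gamma$ of representations equipped with a nilpotent endomorphism, now requiring the representation to be torsion-free. We prove that it is pure by stratifying it by Jordan type, as in \cite{Hua00,Dav,Sch}, and applying the criterion of Atiyah and Bott \cite{AB} on each stratum. Purity shows that the Chow groups $\HH=\bigoplus_\gamma\CH(\fZ_\gamma)$ have Hilbert series
\[
\Exp\Bigl(\sum_{\gamma\neq 0}\frac{a^\theta_\gamma(q)}{q-1}\,x^\gamma\Bigr),
\]
where $\Exp$ is the plethystic exponential. This falls short of positivity, since $\Exp(f)$ can have nonnegative coefficients when $f$ does not. In \cite{Dav} the gap is closed by the cohomological integrality theorem \cite{DM} for the tripled quiver. That theorem treats Serre subcategories and semistable loci, and our condition is in general neither.

We close the gap directly. Letting the eigenvalues of a commuting endomorphism collide defines a commutative product on $\HH$, which makes sense for any torsion-free class. Torus localisation shows that the modules of generators have Krull dimension at most one over the tautological ring. A nonzero module of relations would then have dimension at least two. The Hilbert series above has no room for such a module, so $\HH$ is free. The argument uses no perverse sheaves, vanishing cycles or weights, even for $\theta=0$.

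Commutativity by collision of points is the mechanism used for Coulomb branches in \cite{BFN}, and deducing positivity from freeness goes back to \cite{KS,Efi}. For $\theta=0$, Jindal and Negu\c{t} \cite{JN} use a shuffle presentation to prove that the loop-nilpotent cohomological Hall algebra is supercommutative at $\hbar=0$, and find generators like those of Proposition \ref{cyclic}. Tautological generation is proved for quiver varieties by McGerty and Nevins \cite{MN}, and for preprojective BPS cohomology by Davison and Hennecart \cite{DH}. We do not use these results.

\section{An algebra of nilpotent endomorphisms}
Loops and multiple arrows are allowed in $Q$. For $\gamma\in\mathbb{N}^{Q_0}$ put $|\gamma|=\sum_i\gamma(i)$ and
\[
M_\gamma=\prod_{a\in Q_1}\Hom(\Cp^{\gamma(s(a))},\Cp^{\gamma(t(a))}),\qquad G_\gamma=\prod_{i\in Q_0}\GL_{\gamma(i)},\qquad \fg_\gamma=\operatorname{Lie}G_\gamma,
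\]
so that $\chi(\gamma,\gamma)=\dim G_\gamma-\dim M_\gamma$. We fix $\theta\in\mathbb{R}^{Q_0}$ and write $\theta(\rho)=\theta\cdot\dim\rho$.

\begin{definition}
A representation is \emph{torsion-free} if $\theta\leq 0$ on all its subrepresentations. It is \emph{torsion} if $\theta>0$ on all its nonzero quotients.
\end{definition}

\begin{lemma}\label{torsionpair}
Torsion-free representations are closed under subobjects and extensions, and receive no nonzero maps from torsion representations. Each $\rho$ has a unique torsion subrepresentation $\tor(\rho)$ with torsion-free quotient, namely the smallest subrepresentation on which $\theta$ is maximal. Both properties are open in $M_\gamma$, and are unaffected by algebraic extensions of a finite ground field.
\end{lemma}
\begin{proof}
For $N,T\subset\rho$ we have $\theta(N)=\theta(N\cap T)+\theta((N+T)/T)$. This gives closure under extensions, and shows that the maximisers of $\theta$ are closed under intersection. The smallest maximiser is torsion with torsion-free quotient. Conversely, for any such $T$ the same identity gives $\theta(N)\leq\theta(T)$, with equality only if $N\supset T$. The image of a nonzero map from a torsion to a torsion-free representation would have both $\theta>0$ and $\theta\leq 0$. Having a subrepresentation of a given dimension is a closed condition, which gives openness. Finally, by uniqueness, the torsion part over $\overline{\FF}_q$ is Frobenius-stable, and so descends.
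\end{proof}

Let $M^\theta_\gamma\subset M_\gamma$ be the torsion-free locus. Define
\[
Z_\gamma=\{(\rho,\lambda)\in M^\theta_\gamma\times\fg_\gamma \mid \lambda\text{ is a nilpotent endomorphism of }\rho\},\qquad \fZ_\gamma=[Z_\gamma/G_\gamma].
\]
We write $\CH$ for the rational Chow groups of a complex quotient stack \cite{EG}, graded by the dimension of cycles on the stack. We use the localisation sequence, homotopy invariance and refined Gysin maps \cite[Ch.~6]{Ful} in their equivariant forms. If $G$ is a product of general linear groups with maximal torus $T$ and Weyl group $W$, then $\CH([X/G])=\CH([X/T])^W$ up to a shift of grading \cite[Prop.~6]{EG}. Set
\[
\HH=\HH^\theta=\bigoplus_{\gamma}\HH_\gamma,\qquad \HH_\gamma=\CH(\fZ_\gamma).
\]
The tautological ring $R_\gamma=\CH^*(BG_\gamma)$ consists of the $W$-invariant polynomials in the Chern roots $\xi_1,\dots,\xi_{|\gamma|}$. It acts on $\HH_\gamma$, lowering dimension. Put $u=\sum_k\xi_k\in R_\gamma$.

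Let $\ug=(\gamma_1,\dots,\gamma_n)$ have sum $\gamma$. Let $Y_\ug$ be the variety of triples $(\rho,\lambda,z)\in M^\theta_\gamma\times\fg_\gamma\times\Af^n$ such that $\lambda$ is an endomorphism of $\rho$ with characteristic polynomial $\prod_j(y-z_j)^{\gamma_j(i)}$ at each vertex $i$. Put $\fY_\ug=[Y_\ug/G_\gamma]$. Its fibre over $z=0$ is $\fZ_\gamma$. A direct sum is torsion-free exactly when its summands are. So over the set $U_n\subset\Af^n$ of points with distinct coordinates, the decomposition into generalised eigenspaces gives
\[
\fY_\ug|_{U_n}\cong\fZ_{\gamma_1}\times\dots\times\fZ_{\gamma_n}\times U_n.
\]

\begin{definition}
A \emph{lift} of $c\in\CH(\prod_j\fZ_{\gamma_j})$ is a class $\tilde c\in\CH(\fY_\ug)$ restricting to $c\times[U_n]$. We set $m(c)=0^!\tilde c\in\HH_\gamma$, where $0^!$ is the Gysin map of $0\in\Af^n$. For $a\in\HH_{\gamma_1}$ and $b\in\HH_{\gamma_2}$ we write $ab=m(a\times b)$.
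\end{definition}

Lifts exist by the localisation sequence, and two lifts differ by a sum of classes supported over the hyperplanes $z_j=z_k$. A linear hyperplane $D$ has trivial normal bundle, so $D^!$ kills classes supported over $D$. Since $0^!$ factors through $D^!$, the map $m$ is well defined. It preserves dimension.

\begin{proposition}\label{algebra}
\begin{enumerate}
\item The product makes $\HH$ a commutative graded algebra, and $m(a_1\times\dots\times a_n)=a_1\cdots a_n$.
\item The map $m$ is $R_\gamma$-linear, where $R_\gamma$ acts on its source through $R_\gamma\to\bigotimes_jR_{\gamma_j}$.
\item There is a derivation $\partial$ of $\HH$, preserving each $\HH_\gamma$ and raising dimension by one, with $\partial(u\cap a)=u\cap\partial a+|\gamma|a$ for $a\in\HH_\gamma$.
\item If $M^\theta_\gamma\subset M^{\theta'}_\gamma$ for all $\gamma$, then restriction $\HH^{\theta'}\to\HH^\theta$ is a surjective algebra homomorphism, linear over each $R_\gamma$.
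\end{enumerate}
\end{proposition}
\begin{proof}
Permuting the coordinates of $\Af^n$ shows that $m$ is symmetric in its factors, and the class of the point $\fZ_0$ is a unit. So for (1) it suffices to show that
\[
m(a_1\times\dots\times a_n)=m(a_1a_2\times a_3\times\dots\times a_n).
\]
Let $\alpha$ be a lift of $a_1\times\dots\times a_n$, let $\beta$ be a lift of $a_1\times a_2$, and let $D=\{z_1=z_2\}$. Consider the open subset of $\Af^n$ on which $z_j\neq z_k$ for all pairs other than $\{1,2\}$. Over it, $\fY_\ug$ is an open substack of $\fY_{(\gamma_1,\gamma_2)}\times\prod_{j\geq3}(\fZ_{\gamma_j}\times\Af^1)$. There $\alpha$ and $\beta\times\prod_{j\geq 3}(a_j\times[\Af^1])$ agree away from $D$, so they have the same image under $D^!$. The part of $\fY_{(\gamma_1,\gamma_2)}$ over the diagonal is $\fZ_{\gamma_1+\gamma_2}\times\Af^1$, and by homotopy invariance the Gysin pullback of $\beta$ to it is $a_1a_2\times[\Af^1]$. Hence $D^!\alpha$ is a lift of $a_1a_2\times a_3\times\dots\times a_n$, as required.

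Parts (2) and (4) hold because Chern classes and restriction to open substacks commute with Gysin maps.

For (3), the scalars $\Cp^*\subset G_\gamma$ act trivially on all our varieties. Pullback along the multiplication $G_\gamma\times\Cp^*\to G_\gamma$ therefore defines $\tau\colon\HH_\gamma\to\HH_\gamma[v]$, where $v$ generates $\CH^*(B\Cp^*)$. The same construction applies to $\fY_\ug$, and commutes with exterior products, restrictions and Gysin maps. Thus $\tau(ab)=\tau(a)\tau(b)$. Moreover $\tau(a)\equiv a$ modulo $v$, and $\tau(u\cap a)=(u+|\gamma|v)\cap\tau(a)$. Take $\partial a$ to be the coefficient of $v$ in $\tau(a)$.
\end{proof}

\section{Purity}
Every variety in this section has a definition that makes sense over any field, so we may count its $\FF_q$-points. Chow groups and rational Borel--Moore homology always refer to the complex variety. For a graded vector space $V$ we put $h(V)=\sum_n\dim(V_n)q^n$.

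\begin{definition}
A quotient stack $\mathfrak X=[X/G]$ is \emph{pure} if the following hold.
\begin{enumerate}
\item Its odd Borel--Moore homology vanishes, and the cycle maps $\CH_n(\mathfrak X)\to\HBM_{2n}(\mathfrak X)$ are isomorphisms.
\item The series $h(\CH(\mathfrak X))\in\mathbb{Z}((q^{-1}))$ is the expansion of a rational function whose value at each prime power $q$ is $|X(\FF_q)|/|G(\FF_q)|$.
\end{enumerate}
\end{definition}

For example, $BG$ is pure if $G$ is a product of general linear groups.

\begin{lemma}\label{twoofthree}
Let $S\subset X$ be a closed $G$-invariant subvariety with complement $U$.
\begin{enumerate}
\item If $[S/G]$ and $[U/G]$ are pure, so is $[X/G]$.
\item If $[S/G]$ and $[X/G]$ are pure and $\HBM([S/G])\to\HBM([X/G])$ is injective, then $[U/G]$ is pure.
\item Suppose that $G=H\ltimes N$ with $N$ split unipotent, and that $X\cong X_0\times V$ as an $H$-variety, with $V$ a representation. Then $[X/G]$ is pure if and only if $[X_0/H]$ is.
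\end{enumerate}
\end{lemma}
\begin{proof}
In (1) and (2) the long exact sequence in homology breaks into short exact sequences. Compare these with the localisation sequence of Chow groups using the five lemma, and use additivity of point counts. In (3) the Chow groups and homology of the two stacks agree up to a shift by $\dim V-\dim N$, and the counts differ by the matching power of $q$.
\end{proof}

Given $\ug=(\gamma_1,\dots,\gamma_n)$ with sum $\gamma$, let $E_1\subset\dots\subset E_n=E$ be the standard flag of $Q_0$-graded spaces with $\dim E_j/E_{j-1}=\gamma_j$. Let $M_\ug\subset M_\gamma$ and $P_\ug\subset G_\gamma$ consist of the elements preserving this flag. Let $M^\theta_\ug$ and $M^{\tor}_\ug$ be the open subsets of $M_\ug$ on which the whole representation $E$ is torsion-free, respectively torsion. No condition is imposed on the subquotients of the flag.

\begin{proposition}\label{flags}
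The stacks $[M^\theta_\ug/P_\ug]$ and $[M^{\tor}_\ug/P_\ug]$ are pure.
\end{proposition}
\begin{proof}
We use induction on $|\gamma|$, the case $\gamma=0$ being trivial. Write $P=P_\ug$. For $\ue=(\epsilon_1,\dots,\epsilon_n)$ with sum $\epsilon$, let $S_\ue\subset M_\ug$ be the set of $\rho$ with
\[
\dim(\tor(\rho)\cap E_j)=\epsilon_1+\dots+\epsilon_j\quad\text{for all }j.
\]
These finitely many sets partition $M_\ug$. Define the \emph{height} of $S_\ue$ to be the triple
\[
\Bigl(\theta\cdot\epsilon,\ -|\epsilon|,\ \sum_j|\epsilon_1+\dots+\epsilon_j|\Bigr),
\]
and order heights lexicographically.

Let $\Sigma$ be the Schubert variety of graded subspaces $F\subset E$ of dimension $\epsilon$ with $\dim(F\cap E_j)\geq\epsilon_1+\dots+\epsilon_j$ for all $j$. The locus where all these are equalities is an open $P$-orbit. Let $\tilde S\subset M_\ug\times\Sigma$ be the set of $(\rho,F)$ such that $F$ is a subrepresentation. It is proper over $M_\ug$. For $(\rho,F)\in\tilde S$, Lemma \ref{torsionpair} gives $\theta(\tor(\rho))\geq\theta\cdot\epsilon$, and equality forces $\tor(\rho)\subset F$. So either $\rho$ lies in a stratum of strictly greater height, or $\rho\in S_\ue$ and $F=\tor(\rho)$. In particular, listing the strata by decreasing height makes every initial union closed.

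Fix a coordinate subspace $F$ in the open orbit, with stabiliser $P_F\subset P$ and coordinate complement $F'$. Let $X\subset M_\ug$ be the set of $\rho$ with $\tor(\rho)=F$, which is open in a linear subspace. Over the complement of the higher strata, $\tilde S$ is the smooth variety $P\times_{P_F}X$. Its map to that complement is proper and injective. The differential is injective too, since its kernel lies in $\Hom_Q(F,\rho/F)=0$. Thus $S_\ue$ is a smooth locally closed subvariety and $[S_\ue/P]=[X/P_F]$. The corresponding equality of point counts also holds, because $\tor(\rho)$ is defined over the same finite field as $\rho$.

Passing to the diagonal blocks for $E=F\oplus F'$ puts $[X/P_F]$ in the situation of Lemma \ref{twoofthree}(3), with
\begin{equation}\label{centre}
[X_0/H]=[M^{\tor}_\ue/P_\ue]\times[M^\theta_{\ug-\ue}/P_{\ug-\ue}].
\end{equation}
If $\ue\neq 0,\ug$, both factors are pure by induction. The Chow groups of each factor, and of their product, are generated by Chern classes, so the exterior product map is surjective. By the K\"unneth theorem in homology, (\ref{centre}) is pure. Hence $[S_\ue/P]$ is pure.

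The subgroup $\Cp^*\subset H$ that scales $F$ and fixes $F'$ is central and acts trivially on $X_0$. The normal bundle of $S_\ue$ along $X_0$ is a quotient of a space of maps $F\to F'$, on which this subgroup acts with weight $-1$. By the Atiyah--Bott lemma \cite[Prop.~13.4]{AB}, multiplication by the equivariant Euler class of this bundle is injective. By the self-intersection formula, pushforward in equivariant Borel--Moore homology is injective from $S_\ue$ to any invariant open subset of $M_\ug$ in which $S_\ue$ is closed.

The two remaining strata are $S_0=M^\theta_\ug$ and $S_\ug=M^{\tor}_\ug$. The first is empty if $\theta\cdot\gamma>0$, and the second is empty if $\theta\cdot\gamma\leq0$. Whichever is left is open. Starting from the pure stack $[M_\ug/P]$, remove all the other strata in order of decreasing height. Lemma \ref{twoofthree}(2) applies at each step, and the result follows.
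\end{proof}

For a nilpotent orbit $\OO\subset\fg_\gamma$, let $Z_\OO\subset Z_\gamma$ be the locus where $\lambda\in\OO$. The centraliser $C_\lambda\subset G_\gamma$ of $\lambda\in\OO$ is a semidirect product of a split unipotent group and a Levi subgroup $L_\lambda$. The latter is the product of the general linear groups of the multiplicity spaces of the Jordan blocks.

\begin{theorem}\label{purity}
The stack $\fZ_\gamma$ is pure. The group $\CH([Z_\OO/G_\gamma])$ is generated by the fundamental class under the action of $\CH^*(BL_\lambda)$, and the exterior products $\HH_{\gamma_1}\otimes\HH_{\gamma_2}\to\CH(\fZ_{\gamma_1}\times\fZ_{\gamma_2})$ are surjective.
\end{theorem}
\begin{proof}
Fix $\lambda\in\OO$, and let $M^\lambda_\gamma\subset M_\gamma$ be the linear space of representations commuting with $\lambda$. Then
\[
[Z_\OO/G_\gamma]=[(M^\lambda_\gamma\cap M^\theta_\gamma)/C_\lambda].
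\]
For $\rho\in M^\lambda_\gamma$, the subrepresentations $\ker\lambda^j$ filter $\rho$, and $\lambda^{j}$ embeds $\ker\lambda^{j+1}/\ker\lambda^j$ in $K=\ker\lambda$. By Lemma \ref{torsionpair}, \emph{$\rho$ is torsion-free if and only if $K$ is.}

The space $K$ carries the flag formed by the subspaces $K\cap\im\lambda^j$. Let $\underline\kappa$ be its type. A homomorphism $\Cp[y]/y^k\to\Cp[y]/y^l$ can be nonzero on the socle exactly when $k\leq l$. Hence restriction to $K$ is a linear surjection $M^\lambda_\gamma\to M_{\underline\kappa}$. Likewise $C_\lambda\to P_{\underline\kappa}$ identifies $L_\lambda$ with a Levi subgroup of $P_{\underline\kappa}$. Thus, as an $L_\lambda$-variety, $M^\lambda_\gamma\cap M^\theta_\gamma$ is the product of $M^\theta_{\underline\kappa}$ and a representation. Proposition \ref{flags} and two applications of Lemma \ref{twoofthree}(3) show that $[Z_\OO/G_\gamma]$ is pure. There are finitely many orbits, so $\fZ_\gamma$ is pure by Lemma \ref{twoofthree}(1).

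The second claim holds because $M^\lambda_\gamma\cap M^\theta_\gamma$ is open in a representation of $C_\lambda$. For the same reason exterior products are surjective on each product of two strata. The third claim follows by the localisation sequence.
\end{proof}

\section{Generators}
Let $\HH_+=\bigoplus_{\gamma\neq0}\HH_\gamma$, and let
\[
\fq=\HH_+/\HH_+^2=\bigoplus_{\gamma\neq 0}\fq_\gamma
\]
be the space of algebra generators. By Proposition \ref{algebra}, each $\fq_\gamma$ is a graded $R_\gamma$-module carrying the operator $\partial$. The locus $\lambda=0$ in $\fZ_\gamma$ is $[M^\theta_\gamma/G_\gamma]$. Its fundamental class $e_\gamma$ has dimension $-\chi(\gamma,\gamma)$.

\begin{proposition}\label{cyclic}
The $R_\gamma$-module $\fq_\gamma$ is generated by $e_\gamma$.
\end{proposition}
\begin{proof}
Let $\OO$ be the orbit of a nonzero nilpotent $\lambda_0$. Let $n\geq2$ be minimal with $\lambda_0^n=0$, and put $\gamma_j=\dim(\ker\lambda_0^j/\ker\lambda_0^{j-1})$. Let $Z_{\leq\OO}\subset Z_\gamma$ be the closed subset on which $\dim\ker\lambda^j\geq\dim\ker\lambda_0^j$ at every vertex, for every $j$. It contains $Z_\OO$ as an open subset. We show that every class on $[Z_\OO/G_\gamma]$ extends to a class on $[Z_{\leq\OO}/G_\gamma]$ whose image in $\HH_\gamma$ lies in $\HH_+^2$. Induction over the orbits then proves the proposition.

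Let $\tilde\fg$ be the variety of triples $(F_\bullet,\lambda,z)$, where $F_\bullet$ is a flag of type $\ug$, $z\in\Af^n$, and $(\lambda-z_j)F_j\subset F_{j-1}$ for all $j$. It is irreducible, and smooth over $\Af^n$. Let $\tilde Y\subset M^\theta_\gamma\times\tilde\fg$ be the closure of the locus where $z\in U_n$ and $\rho$ commutes with $\lambda$. Forgetting the flag is a proper map $\pi\colon\tilde Y\to Y_\ug$. Over $U_n$ the endomorphism $\lambda$ is semisimple and determines $F_\bullet$, so
\[
[\tilde Y/G_\gamma]|_{U_n}\cong\prod_j[M^\theta_{\gamma_j}/G_{\gamma_j}]\times U_n.
\]
Let $f$ be a polynomial in the Chern classes of the vertex components of the bundles $F_j/F_{j-1}$. Then $\pi_*(f\cap[\tilde Y])$ is a lift of $f\cap(e_{\gamma_1}\times\dots\times e_{\gamma_n})$. Therefore
\[
c_f=\pi_*(f\cap 0^![\tilde Y]),
\]
which is a class on $[Z_{\leq\OO}/G_\gamma]$, maps into $\HH_+^2$.

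The function $\dim M^\lambda_\gamma$ is upper semicontinuous on $\tilde\fg$, and equals $\sum_j\dim M_{\gamma_j}$ over $U_n$. It takes the same value where $z=0$ and $\lambda\in\OO$, since $\Hom_{\Cp[y]}(\Cp[y]/y^k,\Cp[y]/y^l)$ has dimension $\min(k,l)$. Near such points the spaces $M^\lambda_\gamma$ thus form a vector bundle. Its total space is irreducible, so $\tilde Y$ is the torsion-free locus in it, and is smooth over $\Af^n$ there. At these points necessarily $F_j=\ker\lambda^j$. Hence $c_f$ restricts to $f\cap[Z_\OO]$.

Finally, as a representation of $L_{\lambda_0}$, the space $\ker\lambda_0^j/\ker\lambda_0^{j-1}$ is the sum of the multiplicity spaces of the Jordan blocks of size at least $j$. Taking differences of Chern characters, we see that the classes $f$ exhaust $\CH^*(BL_{\lambda_0})$. The claim follows from Theorem \ref{purity}.
\end{proof}

\begin{proposition}\label{rankone}
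The module $\fq_\gamma$ is free of finite rank over $\QQ[u]$.
\end{proposition}
\begin{proof}
Write $G=G_\gamma$, with diagonal torus $T$ and Weyl group $W$. For a partition $\sigma$ of the standard basis into two nonempty parts, let $\iota\colon Z_\sigma\to Z_\gamma$ be the inclusion of the block diagonal pairs. Let
\[
\operatorname{Av}\colon\CH([Z_\gamma/T])\to\HH_\gamma
\]
be the sum over $W$. It is surjective and $R_\gamma$-linear. We first show that
\begin{equation}\label{av}
\operatorname{Av}\bigl(\iota_*\CH([Z_\sigma/T])\bigr)\subset\HH_+^2.
\end{equation}

We have $Z_\sigma=Z_{\gamma_1}\times Z_{\gamma_2}$, acted on by the Levi subgroup $L=G_{\gamma_1}\times G_{\gamma_2}$, with Lie algebra $\mathfrak l$ and Weyl group $W_L$. Summing first over $W_L$, we need only treat $\sum_{w\in W/W_L}w\iota_*c$ for $c\in\CH([Z_\sigma/L])$. Adding the scalars $z_1,z_2$ to the two blocks of $\lambda$ defines an $L$-equivariant closed embedding $\tilde\iota\colon Z_\sigma\times\Af^2\to Y_{(\gamma_1,\gamma_2)}$. The $T$-equivariant class
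\[
\tilde c=\sum_{w\in W/W_L}w\,\tilde\iota_*(c\times[\Af^2])
\]
is $W$-invariant, so it is a class on $\fY_{(\gamma_1,\gamma_2)}$.

Over $U_2$ the variety $Y_{(\gamma_1,\gamma_2)}$ is $G\times_L(Z_\sigma\times U_2)$, which fibres over $G/L$. A $G$-equivariant class on it corresponds to its Gysin restriction to the fibre over the base point. The term of $\tilde c$ indexed by $w$ is supported on the fibre over $wL$. So only $w=1$ contributes, and the self-intersection formula shows that $\tilde c$ is a lift of $c_{\mathrm{top}}(\fg_\gamma/\mathfrak l)\cap c$. Thus
\[
\sum_{w\in W/W_L}w\iota_*c=0^!\tilde c=m\bigl(c_{\mathrm{top}}(\fg_\gamma/\mathfrak l)\cap c\bigr).
\]
This lies in $\HH_{\gamma_1}\HH_{\gamma_2}$ by the last claim of Theorem \ref{purity}, proving (\ref{av}).

By (\ref{av}) and the localisation sequence, $\fq_\gamma$ is a quotient $R_\gamma$-module of $\CH([Z^\circ/T])$, where $Z^\circ=Z_\gamma\setminus\bigcup_\sigma Z_\sigma$. The torus $T/\Cp^*$ acts freely on $Z^\circ$. The differences $\xi_k-\xi_l$ are therefore Chern classes of line bundles on the finite-dimensional algebraic space $Z^\circ/(T/\Cp^*)$. So some power $\mathfrak a^r$ of the ideal they generate annihilates $\CH([Z^\circ/T])$. The ring $R_\gamma/(R_\gamma\cap\mathfrak a^r)$ embeds in $\QQ[\xi_1,\dots,\xi_{|\gamma|}]/\mathfrak a^r$, which is finite over $\QQ[u]$. By Proposition \ref{cyclic}, $\fq_\gamma$ is finite over $\QQ[u]$.

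It remains to exclude $u$-torsion. Suppose that $u\cap a=0$ with $0\neq a\in\fq_\gamma$. Dimensions are bounded above, so there is a largest $k$ with $\partial^ka\neq0$. Then
\[
0=\partial^{k+1}(u\cap a)=(k+1)|\gamma|\,\partial^ka,
\]
a contradiction. A finitely generated graded $\QQ[u]$-module without $u$-torsion is free.
\end{proof}

\section{Kac polynomials}
For a series $f$ in the variables $x_i$, $i\in Q_0$, with no constant term and with coefficients in $\QQ(q)$ or $\QQ((q^{-1}))$, put $\Exp(f)=\exp\sum_{l\geq1}f(q^l,x^l)/l$. The counting identity in the next lemma is standard \cite{Hua00,Sch,Moz}. We recall its proof.

\begin{lemma}\label{count}
The function $a^\theta_\gamma(q)$ is a polynomial in $\QQ[q]$, and
\begin{equation}\label{series}
\sum_\gamma h(\HH_\gamma)x^\gamma=\Exp\Bigl(\sum_{\gamma\neq0}\frac{a^\theta_\gamma(q)}{q-1}\,x^\gamma\Bigr).
\end{equation}
\end{lemma}
\begin{proof}
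Fix a prime power $q$. By Theorem \ref{purity}, the value of $h(\HH_\gamma)$ at $q$ is the sum, over isomorphism classes of torsion-free $\rho$ of dimension $\gamma$, of the number of nilpotent endomorphisms of $\rho$ divided by $|\Aut\rho|$. Write $\rho=\bigoplus\rho_j^{n_j}$ with the $\rho_j$ distinct indecomposables, and let the residue field of $\End\rho_j$ have $q_j$ elements. The summand equals $\prod_jq_j^{n_j^2-n_j}/|\GL_{n_j}(\FF_{q_j})|$. By Euler's identity,
\[
\sum_{n\geq 0}\frac{q^{n^2-n}}{|\GL_n(\FF_q)|}\,y^n=\exp\sum_{k\geq1}\frac{y^k}{k(q^k-1)}.
\]
Let $I_{\gamma,r}$ count the torsion-free indecomposables of dimension $r\gamma$ with residue field $\FF_{q^r}$. These correspond to Frobenius orbits of size $r$ of torsion-free indecomposables of dimension $\gamma$ over $\overline{\FF}_q$. Hence $a^\theta_\gamma(q^l)=\sum_{r\mid l}rI_{\gamma,r}$, and the logarithm of the left-hand side of (\ref{series}) takes the value
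\[
\sum_{\gamma,r,k}\frac{I_{\gamma,r}\,x^{rk\gamma}}{k(q^{rk}-1)}=\sum_{\gamma,l}\frac{a^\theta_\gamma(q^l)}{l(q^l-1)}\,x^{l\gamma}.
\]
By induction on $|\gamma|$, the function $a^\theta_\gamma$ is rational in $q$, and (\ref{series}) holds. A rational function over $\QQ$ with integer values at all prime powers is a polynomial.
\end{proof}

Let $B^\theta_\gamma$ be the quotient of $R_\gamma$ by the annihilator of $\fq_\gamma/u\fq_\gamma$. By Propositions \ref{cyclic} and \ref{rankone} it is a finite-dimensional graded ring, possibly zero.

\begin{theorem}\label{main}
For every finite quiver $Q$ and every $\theta\in\mathbb{R}^{Q_0}$, there is an isomorphism of graded algebras $\HH^\theta\cong\Sym(\fq)$, and for every $\gamma\neq0$,
\[
a^\theta_\gamma(q)=\sum_{j\geq0}\dim(B^\theta_\gamma)_j\;q^{\,1-\chi(\gamma,\gamma)-j}.
\]
In particular $a^\theta_\gamma\in\mathbb{N}[q]$, and it is zero or monic of degree $1-\chi(\gamma,\gamma)$. If every complex representation that is torsion-free for $\theta$ is torsion-free for $\theta'$, then $B^\theta_\gamma$ is a quotient of $B^{\theta'}_\gamma$, and $a^{\theta'}_\gamma-a^\theta_\gamma\in\mathbb{N}[q]$.
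\end{theorem}
\begin{proof}
Let $b_\gamma(q)$ be the Laurent polynomial on the right-hand side of the asserted formula. Propositions \ref{cyclic} and \ref{rankone} give $h(\fq_\gamma)=b_\gamma(q)/(q-1)$. Multiplication defines a surjection
\[
\Sym(\fq)\longrightarrow\bigoplus_{n\geq0}\HH_+^n/\HH_+^{n+1}.
\]
In degree $\gamma$ it is a map of finitely generated $R_\gamma$-modules, by Proposition \ref{algebra}(2). Its kernel $N_\gamma$ lies in $\bigoplus_{n\geq2}\Sym^n(\fq)_\gamma$.

We claim that $N_\gamma$, if nonzero, has Krull dimension at least two. As an $R_\gamma$-module, $\Sym^n(\fq)_\gamma$ embeds in the sum of the modules $\fq_{\gamma_1}\otimes\dots\otimes\fq_{\gamma_n}$ with $\sum_j\gamma_j=\gamma$. Such a tensor product is a module over $R'=\bigotimes_jR_{\gamma_j}$. By Proposition \ref{rankone} it is free over $\QQ[u_1,\dots,u_n]\subset R'$, where $u_j$ is the element $u$ of the $j$th factor. So for any nonzero element $w$ of it, $R'/\operatorname{Ann}_{R'}(w)$ contains this polynomial ring, and has dimension at least $n$. Since $R'$ is finite over $R_\gamma$, the ring $R_\gamma/\operatorname{Ann}_{R_\gamma}(w)$ has the same dimension. This proves the claim. By the Hilbert--Serre theorem, if $N_\gamma\neq0$ then $h(N_\gamma)$ has a pole of order at least two at $q=1$.

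We now show that $b_\gamma=a^\theta_\gamma$, by induction on $|\gamma|$. The Hilbert series of $\Sym(\fq)$ is $\Exp(\sum_\delta b_\delta x^\delta/(q-1))$. Compare the coefficient of $x^\gamma$ with that in (\ref{series}). By induction, the contributions of all $\delta\neq\gamma$ agree, leaving
\[
h(N_\gamma)=\frac{b_\gamma(q)-a^\theta_\gamma(q)}{q-1}.
\]
By Lemma \ref{count}, the right-hand side has at most a simple pole at $q=1$. Therefore $N_\gamma=0$ and $b_\gamma=a^\theta_\gamma$. Any graded lift of $\fq$ to $\HH_+$ then generates $\HH$ freely.

A nonzero quotient of $R_\gamma$ is one-dimensional in degree zero, which gives the leading term. The last assertion follows from Proposition \ref{algebra}(4), which gives an $R_\gamma$-linear surjection between the modules $\fq_\gamma/u\fq_\gamma$ for $\theta'$ and for $\theta$.
\end{proof}

Let $\zeta\in\mathbb{R}^{Q_0}$ and $\kappa\in\mathbb{R}_{>0}^{Q_0}$, and define the slope $\mu(\delta)=(\zeta\cdot\delta)/(\kappa\cdot\delta)$. Write $\mu_{\max}(\rho)$ for the largest slope of a nonzero subrepresentation of $\rho$.

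\begin{corollary}\label{slopes}
For every $\nu\in\mathbb{R}$, the number $a_{\gamma,\nu}(q)$ of isomorphism classes of absolutely indecomposable $\rho$ of dimension $\gamma$ with $\mu_{\max}(\rho)=\nu$ is a polynomial with nonnegative integer coefficients. The Kac polynomial is the finite sum $a_\gamma=\sum_\nu a_{\gamma,\nu}$.
\end{corollary}
\begin{proof}
We have $\mu_{\max}(\rho)\leq\nu$ exactly when $\rho$ is torsion-free for $\zeta-\nu\kappa$. Choose $\nu'<\nu$ such that no nonzero $\delta\leq\gamma$ has slope in $(\nu',\nu)$. Then $a_{\gamma,\nu}=a^{\zeta-\nu\kappa}_\gamma-a^{\zeta-\nu'\kappa}_\gamma$, and Theorem \ref{main} applies.
\end{proof}

Passing to the opposite quiver gives the same results for torsion classes and for the minimal slope.

\begin{example}\label{sharp}
The corollary does not extend to full Harder--Narasimhan types. Let $Q$ have vertices $i,j,k,v_1,\dots,v_4$ and arrows $i\to v_l$, $v_l\to j$, $v_l\to k$ for $1\leq l\leq4$. Let $\kappa=(1,\dots,1)$. Let $\zeta$ take the values $2,-1,-2$ at $i,j,k$, and vanish at the $v_l$. Put
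\[
\alpha=i+j+\sum_lv_l,\qquad\beta=k+\sum_lv_l,
\]
so that $\mu(\alpha)=1/6$ and $\mu(\beta)=-2/5$.

A representation $A$ of dimension $\alpha$ is semistable exactly when it is generated at $i$, and it is then stable. Such $A$ are parametrised by $\mathbb{P}^3$, with the maps $v_l\to j$ as homogeneous coordinates. There is a unique semistable $A'$ of dimension $\beta$, and it is stable. The dimension of $\Ext^1(A',A)$ is the number $r$ of vanishing coordinates of $A$. The indecomposables of Harder--Narasimhan type $(\alpha,\beta)$ are the nonsplit extensions, so their number is
\[
\sum_{r=1}^3\binom4r(q-1)^{3-r}\,\frac{q^r-1}{q-1}=14q^2-4q+2.
\]

If we only require $\mu_{\max}=1/6$, the subrepresentation $A$ is as before but the quotient is arbitrary. Each vanishing coordinate then contributes a point of $\mathbb{P}^1$, recording the two arrows leaving the second basis vector at $v_l$. At least one of these points must differ from $0$ and $\infty$, and we divide by the scalars at $k$. This replaces $q^r-1$ by $(q+1)^r-2^r$ in the sum, and gives $a_{\alpha+\beta,1/6}=14q^2+20q+14$.
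\end{example}

\begin{remark}
Let $Q$ be acyclic, let $V$ be a representation with $\Ext^1(V,V)=0$, and put $\theta=\chi(\dim V,-)$. Then $\rho$ is torsion-free exactly when $\Hom(V,\rho)=0$. Indeed, if this group vanishes then $\theta\leq0$ on all subrepresentations. Otherwise the sum $N$ of the images of all maps $V\to\rho$ has $\Ext^1(V,N)=0$, so that $\theta(N)>0$. Thus Theorem \ref{main} covers the torsion-free classes of tilting theory, as well as the semistable case $\theta\cdot\gamma=0$.
\end{remark}

\begin{remark}
Positivity fails for intersections of two torsion-free classes. For the oriented cycle with two vertices and $\gamma=(1,1)$, the weights $(1,-1)$ and $(-1,1)$ together force both arrows to be nonzero, and the count is $q-1$. We have not decided whether positivity holds when the slopes for a single stability condition are bounded both above and below. Nor have we proved an analogue for $a^\theta_\gamma(0)$ of Kac's constant term conjecture.
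\end{remark}

\end{document}
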